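\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\title{\bf Breakpoints of Time-Varying Semidefinite Programs\\ and of Time-Optimal Controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how irregular the optimal solutions of a continuous-time optimization problem with polynomial data can be forced to be. We prove that a time-varying semidefinite program that attains its optimal value attains it at a function that is real analytic outside a closed set of measure zero. No strict feasibility, nondegeneracy, or separation assumption is needed. For continuous linear programs, the exceptional set can be taken to be countable, although in general not finite. We then show that both results depend on convexity: a single polynomial equation can force every optimal solution to be discontinuous on a Cantor set of positive measure. The same construction gives a polynomial single-input control system, and two points, such that every time-optimal trajectory between them switches on a set of positive measure. This answers a question of Agrachev in the negative and shows that the open dense set in Sussmann's regularity theorem need not have full measure.
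\end{abstract}

{\bf Index Terms.} Semidefinite programming, continuous linear programs, regularity of optimal controls, chattering, subanalytic geometry.

\section{Introduction}

A \emph{time-varying semidefinite program} (TV-SDP), as introduced by Ahmadi and El Khadir \cite{AE}, is the problem
\begin{equation}\label{eq:tvsdp}
\begin{array}{ll}
\underset{u}{\sup} & \int_0^1 \ip{c(t)}{u(t)}\,dt\\[1mm]
\text{subject to} & A_0(t)+\sum_{i=1}^k u_i(t)A_i(t)+\sum_{i=1}^k\int_0^t u_i(s)D_i(t,s)\,ds\succeq 0\quad \forall t\in[0,1]\text{ a.e.}
\end{array}
\end{equation}
The unknown $u:[0,1]\to\R^k$ is bounded and measurable. The vector $c$ and the symmetric matrices $A_i$ and $D_i$ have polynomial entries. The integrals in the constraint are the \emph{kernel terms}. When all matrices are diagonal, \eqref{eq:tvsdp} is a \emph{continuous linear program} (CLP).

We call $t$ a \emph{breakpoint} of $u$ if there is no neighborhood of $t$ on which $u$ agrees almost everywhere with a real analytic function. The breakpoints form a closed set, and our question is how small this set can be made by choosing among the optimal solutions. Smooth solutions are the ones that can be implemented, and numerical methods for \eqref{eq:tvsdp} search over polynomials or piecewise polynomials. A structure theory of optimal solutions is among the open directions listed in \cite[Section 6]{AE}.

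Kernel terms can force infinitely many breakpoints. As an illustration, consider the following variant of Fuller's problem \cite{Fu,ZB}: minimize $\int_0^3|y|\,dt$ subject to $|y''|\le1$, with $y(0)$ and $y'(0)$ given. After a rescaling of time, this is a CLP whose unknowns are $y''$ and an upper bound on $|y|$. Let $r\in(0,\frac12)$ solve $\arctan r^2+2\arctan r=\frac\pi4$, let $\ell=(2+2r^4)^{1/4}$, and let
$$\phi(t)=1+\frac{2(ir^2-1)}{\ell(1+ir)}\,t+\frac{1-i}{2}\,t^2 .$$
Then $\phi(\ell)=ir^2$, $\phi'(\ell)=ir\phi'(0)$, and $\phi$ maps $(0,\ell)$ into the open first quadrant. Concatenate the arcs $(ir^2)^j\phi(t/r^j)$, $0\le t\le\ell r^j$, for $j=0,1,\dots$, and continue by zero up to time $3$. This gives a $C^1$ function $\psi_1+i\psi_2$ with $\psi_1''=\sgn\psi_2$ and $\psi_2''=-\sgn\psi_1$ a.e. If $y$ is feasible and has the initial data of $\psi_1$, then
$$\int_0^3\big(|y|-|\psi_1|\big)\,dt\ \ge\ -\int_0^3\psi_2''\,(y-\psi_1)\,dt\ =\ \int_0^3\big(|\psi_2|-\psi_2y''\big)\,dt\ \ge\ 0 .$$
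Hence $\psi_1$ is optimal, and every optimal $y''$ equals $\sgn\psi_2$ wherever $\psi_2\neq0$. It therefore switches infinitely often.

We show that countably many breakpoints always suffice for a CLP, and that a set of measure zero always suffices for a TV-SDP. Neither statement survives the addition of one nonconvex polynomial constraint.

\subsection{Related literature}

CLPs go back to Bellman \cite{Be}. The known results on the form of their solutions mostly concern \emph{separated} problems, in which the matrices are constant and no constraint mixes kernel and non-kernel terms. For bounded problems of this type, Anderson, Nash, and Perold \cite{ANP} obtained piecewise-constant optimal solutions for linear data. Pullan \cite{Pu} obtained finitely many breakpoints for piecewise-analytic data. For TV-SDPs without kernel terms, the local behavior of the solution path is classified in \cite{BHKM}. We know of no earlier bound on the measure or the cardinality of the set of breakpoints for general TV-SDPs or general CLPs.

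The same question has a long history in optimal control, where the basic model is time-optimal steering of
\begin{equation}\label{eq:affine}
X'=f(X)+u\,g(X),\qquad |u|\le1 .
\end{equation}
The closest work to ours is that of Sussmann \cite{Su}. He showed that $C^\infty$ systems admit no regularity theorem at all. For real analytic systems, he showed that an optimal control, when one exists, can be chosen analytic on an open dense set. Agrachev \cite[Problem I]{Ag} asked whether, for analytic $f$ and $g$, two points joined by a time-optimal trajectory can always be joined by one with at most countably many switching points (points where the trajectory is not smooth). To our knowledge it has been open even whether a switching set of positive measure can always be avoided. For \emph{generic} smooth $f$ and $g$, countability was proved by Boarotto and Sigalotti \cite{BS}.

Our proofs borrow several ideas. Subanalytic stratifications are used for regularity in \cite{Su}. The monotonicity in Lemma~\ref{lem:monotone} is a classical property of convex Hamiltonian systems \cite{Ro}. The chain of subspaces in Lemma~\ref{lem:enter} is modeled on the invariant subspace algorithm of linear control \cite{Wo}, and our use of the Borsuk--Ulam theorem resembles that of Hobby and Rice \cite{HR}. Gluing flat bumps that solve one algebraic differential equation is an idea of Rubel \cite{Ru} and Duffin \cite{Du}. Their bumps can be placed anywhere, whereas ours exist only at certain arithmetic locations.

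\subsection{Organization and contributions of the paper}

In Section~\ref{sec:sdp}, we prove that every feasible solution of a TV-SDP can be replaced by an equally good one whose breakpoints have measure zero (Theorem~\ref{thm:sdp}). There are two main steps. The first produces a Lagrange multiplier near the breakpoints without a constraint qualification (Lemmas~\ref{lem:enter} and~\ref{lem:mult}). The second shows that a solution with a multiplier cannot keep leaving and rejoining a family of analytic solutions.

In Section~\ref{sec:lp}, we improve ``measure zero'' to ``countable'' for CLPs (Theorem~\ref{thm:lp}). In Section~\ref{sec:cantor}, which can be read independently, we construct the nonconvex example (Theorem~\ref{thm:cantor}) and answer Agrachev's question (Corollary~\ref{cor:agrachev}). Section~\ref{sec:future} lists questions that we leave open.

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm and $\sigma_K(\nu)=\max_{w\in K}\ip{\nu}{w}$ for the support function of a compact set $K$. The letter $C$ denotes constants that may change from line to line. A set or map is \emph{definable} if it is globally subanalytic. We use the following standard facts \cite{DM}.
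\begin{itemize}
\item[(D1)] Semialgebraic sets are definable, and so are restrictions of analytic maps to compact semialgebraic subsets of their domains. Any set described from definable sets by a first-order formula is definable.
\item[(D2)] A definable family of nonempty sets has a definable selection.
\item[(D3)] The domain of a definable map has a finite cylindrical decomposition into cells, which are definable analytic manifolds, such that the map is analytic on each cell.
\item[(D4)] If $f,g$ are continuous and definable on a compact set and $g^{-1}(0)\subseteq f^{-1}(0)$, then $|f|\le C|g|^\gamma$ for some $\gamma\in(0,1]$ ({\L}ojasiewicz's inequality). In particular, such functions are H\"older continuous.
\end{itemize}

\section{TV-SDPs Have Optimal Solutions That Are Analytic Almost Everywhere}\label{sec:sdp}

\begin{thm}\label{thm:sdp}
For every feasible solution $\bar u$ of \eqref{eq:tvsdp}, there is a feasible solution $u$ with the same objective value whose breakpoints form a set of measure zero.
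\end{thm}

The optimal value is attained whenever the feasible set is nonempty and bounded \cite[Theorem 3]{AE}. Every such TV-SDP therefore has an optimal solution that is analytic on an open set of full measure, and in particular Riemann integrable.

\subsection{Reduction to minimal trajectories}

\begin{definition}
A \emph{convex system} on a bounded open interval $J$ consists of
\begin{itemize}
\item an analytic family of injective matrices $B(t)\in\R^{n\times k}$,
\item a uniformly bounded definable family of closed convex sets $\Gamma_t\subseteq\R^n\times\R^k$,
\item a strictly convex quadratic function $q(t,\cdot)$ on $\R^n$ with coefficients analytic in $t$.
\end{itemize}
It is \emph{polyhedral} if $\Gamma_t=\{w\mid M(t)w\le b(t)\}$ with $M$ and $b$ analytic. A \emph{trajectory} is a pair $w=(x,u)$ with $x$ absolutely continuous, $x'=Bu$, and $w(t)\in\Gamma_t$ a.e. It is \emph{minimal} if, on each compact subinterval, it minimizes $\int q(t,x)\,dt$ among the trajectories with the same values of $x$ at the two ends. It is \emph{strictly feasible} on an interval if, almost everywhere there, $\Gamma_t$ contains a ball of fixed positive radius around $w(t)$.
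\end{definition}

\begin{prop}\label{prop:main}
Let $w^*=(x^*,u^*)$ be a minimal trajectory of a convex system, and let $\Sigma$ be the set of breakpoints of $x^*$. Then (a) $\Sigma$ has measure zero, and (b) $\Sigma$ is countable if the system is polyhedral.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Let $x(t)$ be the vector of moments $\int_0^ts^ju_i(s)\,ds$, with $j$ ranging from $0$ to the degree of the data. Then $x'=B(t)u$ with $B(t)$ injective. The objective is a linear function of $x(1)$, and the constraint is a linear matrix inequality in $(x(t),u(t))$ with polynomial coefficients. Define $\Gamma_t$ by this inequality together with the bound $\|\bar u\|_\infty$ on all coordinates, and let $q=|x|^2$.

The controls of the trajectories with the same $x(0)$ and $x(1)$ as $\bar u$ form a weakly compact subset of $L^2$. Hence one of these trajectories minimizes $\int_0^1|x|^2dt$. It is minimal and has the same objective value as $\bar u$. Since $u$ is part of $x'$, Proposition~\ref{prop:main}(a) gives the result.
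\end{proof}

We prove the two parts of the proposition together for as long as possible. A set of times is \emph{negligible} if it has measure zero, in part (a), or if it is countable, in part (b). A point $t$ of a set $T$ is \emph{thick} if $T\cap(t-\varepsilon,t)$ and $T\cap(t,t+\varepsilon)$ are non-negligible for all $\varepsilon>0$. In both cases, the points of $T$ that are not thick form a negligible set.

From now on, suppose that $\Sigma$ is non-negligible, and that $n+k$ is as small as possible among all such counterexamples (among polyhedral ones in part (b)). We may replace $J$ by any subinterval that meets $\Sigma$ in a non-negligible set. In this way any given analytic function can be made definable, and can be made nowhere zero unless it vanishes identically.

\begin{lemma}\label{lem:norel}
Let $I$ be an open interval with $\Sigma\cap I$ non-negligible. There are no analytic functions $a\not\equiv0$ and $\beta$ such that $\ip{a(t)}{w^*(t)}=\beta(t)$ a.e.\ on $I$.
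\end{lemma}

\begin{proof}
Suppose first that the relation involves a coordinate of $u$. After shrinking $I$, we can solve for this coordinate. Substitution gives $x'=Ax+\tilde B\tilde u+f$ with $\tilde u\in\R^{k-1}$ and $\tilde B$ injective. Put $x=\Psi\tilde x+x_0$, where $\Psi$ is a fundamental matrix of $A$ and $x_0'=Ax_0+f$. Then $\tilde x'=\Psi^{-1}\tilde B\tilde u$. Pulling back $\Gamma_t$ and $q$ preserves minimality, polyhedrality, and breakpoints, so we get a smaller counterexample.

Suppose next that the relation is $\ip{a}{x^*}=\beta$. Repeated differentiation leads to the first case, unless $B^Ta^{(j)}\equiv0$ for all $j\ge0$. In that event $B(t)^Ta(s)=0$ for all $s,t\in I$, by analyticity. If $a(s)\ne0$, then $\ip{a(s)}{x}$ is constant along every trajectory. Restricting $x$ to the corresponding hyperplane again gives a smaller counterexample.
\end{proof}

By (D2), (D3), and Lemma~\ref{lem:norel}, the times at which $\Gamma_t$ has empty interior meet $\Sigma$ in a negligible set. We may therefore assume that every $\Gamma_t$ has an interior point. For each rational $\nu$, the function $t\mapsto\sigma_{\Gamma_t}(\nu)$ has finitely many discontinuities. So the definable set of times at which $\Gamma_t$ is discontinuous in the Hausdorff metric is countable, and hence finite. Choose a thick point of $\Sigma$ outside this set, and run a trajectory with constant control through an interior point of $\Gamma_t$ at that time. After shrinking $J$, we may assume that $\Gamma_t$ is continuous and that, for some $\rho>0$ and some analytic trajectory $e=(x_e,u_e)$,
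\begin{equation}\label{eq:ball}
\Gamma_t\text{ contains the ball of radius $\rho$ around $e(t)$ for all }t\in J.
\end{equation}

\subsection{Analytic solutions through the breakpoints}

The next lemma says that, on a non-negligible part of any given non-negligible set of times, a solution of a definable differential inclusion lies on an analytic family of solutions.

\begin{lemma}\label{lem:slide}
Let $T\subseteq J$ be non-negligible, let $F\subseteq J\times\R^N\times\R^N$ be definable, and let $z:J\to\R^N$. Suppose that whenever $t_j\to t\in T$ with $t_j\ne t$, a subsequence of $(z(t_j)-z(t))/(t_j-t)$ converges to some $v$ with $(t,z(t),v)\in F$. Then there are an open interval $I$, a closed ball $\Lambda\subseteq\R^d$ with $d\ge0$, a map $\zeta$ analytic near $\bar I\times\Lambda$, a non-negligible set $T'\subseteq T\cap I$, and a continuous map $\lambda:T'\to\operatorname{int}\Lambda$ such that
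\begin{itemize}
\item[(i)] $(t,\zeta,\partial_t\zeta)\in F$ on $I\times\Lambda$,
\item[(ii)] $z(t)=\zeta(t,\lambda(t))$ for all $t\in T'$,
\item[(iii)] if $Y\subseteq I\times\Lambda$ is definable and has empty interior, then $\{t\in T'\mid (t,\lambda(t))\in Y\}$ is negligible.
\end{itemize}
\end{lemma}

\begin{proof}
Among the definable sets $S$ for which $T_S=\{t\in T\mid(t,z(t))\in S\}$ is non-negligible, take one of least dimension. By (D3), we may assume that it is an analytic manifold. If $t$ is a non-isolated point of $T_S$, then $S$ has a tangent vector $(1,v)$ at $(t,z(t))$ with $(t,z(t),v)\in F$. The points of $S$ with such a tangent vector form a definable set. By (D2) and (D3), this set contains a cell $S'$ with $T_{S'}$ non-negligible on which $v$ can be chosen analytically. Since $\dim S$ is least, $S'$ is open in $S$.

Take a thick point $t_0$ of $T_{S'}$, and let $(t,\lambda)\mapsto(t,\zeta(t,\lambda))$ be a flow box of the vector field $(1,v)$ on $S'$ around $(t_0,z(t_0))$. The hypothesis implies that $z$ is continuous at each point of $T$, so (i) and (ii) hold with $T'$ the part of $T_{S'}$ near $t_0$. In (iii), the image of $Y$ in $S'$ is definable and has smaller dimension than $S$.
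\end{proof}

\subsection{A multiplier exists near the breakpoints}

The trajectory $e$ does not meet the boundary conditions of $x^*$, so it cannot serve as a Slater point. The following lemma provides a substitute.

\begin{lemma}\label{lem:enter}
There are $s_1<s_2$ in $J$ with $\Sigma\cap(s_1,s_2)$ non-negligible, and trajectories $w^1,w^2$ on $[s_1,s_2]$ with $x^i(s_i)=x^*(s_i)$, that are strictly feasible on every compact subinterval of $(s_1,s_2)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:slide} to $z=x^*$, $T=\Sigma$, and $F=\{(t,x,B(t)u)\mid(x,u)\in\Gamma_t\}$. Its hypothesis holds because the sets $\Gamma_t$ are compact, convex, and continuous in $t$. We obtain analytic trajectories $\omega(\cdot,\lambda)$ on $I$ with states $\zeta(\cdot,\lambda)$. We show that for all $s\in T'$ outside a negligible set, some trajectory starts from $x^*(s)$ at time $s$ and is strictly feasible on the compact subintervals of $I$ to the right of $s$. Together with its time reversal, this proves the lemma.

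Let $\mathcal E$ be the convex hull of the trajectories $\omega(\cdot,\lambda)$, $\lambda\in\Lambda$, and $e+(a,0)$, $|a|\le\rho$. Let $X_t$ be the set of their states at time $t$. It is compact and convex, it contains the ball of radius $\rho$ around $x_e(t)$, and it contains $x^*(t)$ when $t\in T'$.

\emph{Step 1: a chain of subspaces.} For $(t,\lambda)\in I\times\Lambda$ and $p,\pi\in\R^n$, let
$$g_0(t,\lambda;p,\pi)=\sigma_{\Gamma_t-\omega(t,\lambda)}\big(\pi,B(t)^Tp\big)+\sigma_{X_t-\zeta(t,\lambda)}(-p).$$
Both terms are nonnegative. Given $g_i$, let $V_i(t,\lambda)$ be the span of the vectors $p$ such that $g_i(t,\lambda;p,\pi)=0$ for some $\pi$. Let $\Pi_i(t,\lambda)$ be the orthogonal projector onto $V_i^\perp$, and set
$$g_{i+1}=g_i+|\Pi_i\pi+(\partial_t\Pi_i)p| .$$
By (D3), there is a dense open definable set $U\subseteq I\times\Lambda$ on which $\Pi_0,\dots,\Pi_{n+1}$ are defined and analytic. There each $g_i$ is continuous and definable, and it is convex and positively homogeneous in $(p,\pi)$.

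The spaces $V_i$ decrease, so on each component of $U$ we have $V_m=V_{m+1}$ for some $m\le n$. After shrinking $U$ to a smaller dense open definable set, we can choose zeros $(p_l,\pi_l)$ of $g_{m+1}$, analytic on that component, such that the $p_l$ form a basis of $V_m$.

By Lemma~\ref{lem:slide}(iii), it suffices to treat thick points $s$ of $T'$ with $(s,\lambda(s))\in U$. Fix such an $s$, fix $\lambda=\lambda(s)$, and drop $\lambda$ from the notation. Subtract $\omega(\cdot,\lambda)$ from all trajectories, so that $0\in\Gamma_t$, $0\in X_t$, and $x^*(s)=0$.

\emph{Step 2: $V_m=\{0\}$.} Suppose not. Differentiating $\Pi_mp_l=0$ and using $g_{m+1}(t;p_l,\pi_l)=0$ gives $\pi_l-p_l'\in V_m$. Write $\pi_l-p_l'=\sum_jH_{jl}p_j$, solve $\theta'=H\theta$ with $\theta(s)=(1,\dots,1)$, and let $p=\sum_l\theta_lp_l$. Then $p$ is analytic, $p(s)\ne0$, and $p'=\sum_l\theta_l\pi_l$. Near $s$ all $\theta_l$ are positive, so $g_0(t;p,p')=0$.

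The vanishing of the first term of $g_0$ shows that $\ip{p}{x^*}$ is nonincreasing near $s$. The vanishing of the second shows that it is nonnegative on $T'$ near $s$. Since it is zero at $s$, it vanishes on an interval to the right of $s$. This contradicts Lemma~\ref{lem:norel}.

\emph{Step 3: a quantitative version.} Fix a compact interval $I_0$ around $s$, of length at most one, with $I_0\times\{\lambda\}\subseteq U$. We claim that for every $L>0$ and $i\le m$ there are $C,\gamma>0$ such that, for every $[a,b]\subseteq I_0$ and every absolutely continuous $p$ on $[a,b]$,
\begin{equation}\label{eq:obs}
\sup|p|+\int_a^b|p'|\le L\quad\Longrightarrow\quad\int_a^b|p|\le C\Big(\int_a^b g_i(t;p,p')\,dt\Big)^{\gamma}.
\end{equation}
Let $\eta\in(0,1]$ be an upper bound on the last integral; larger values need no argument. By (D4) and homogeneity, $|\Pi_ip|\le C|(p,\pi)|^{1-\gamma_1}g_i(t;p,\pi)^{\gamma_1}$ for some $\gamma_1\in(0,1]$. H\"older's inequality then gives $\int_a^b|\Pi_ip|\le C\eta^{\gamma_1}$. For $i=m$ this is the claim, by Step 2.

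For $i<m$ we use downward induction. Let $h=\eta^{\gamma_1/2}$. We may assume $b-a>h$, since otherwise $\int_a^b|p|\le Lh$. On $[a,b-h]$, the average $\bar p(t)=\frac1h\int_t^{t+h}p$ satisfies the same bound $L$, and $\int_a^b|p|\le\int_a^{b-h}|\bar p|+2Lh$. Jensen's inequality and the H\"older continuity of $g_i$ in $t$ give
$$\int_a^{b-h} g_i(t;\bar p,\bar p')\,dt\le\eta+Ch^{\gamma_2}$$
for some $\gamma_2>0$. Moreover,
$$\Pi_i\bar p'+\Pi_i'\bar p=\frac{(\Pi_ip)(t+h)-(\Pi_ip)(t)}{h}+\Pi_i'(t)\big(\bar p(t)-p(t+h)\big)+O(h),$$
and the $L^1$ norm of this function is at most $C(\eta^{\gamma_1}/h+h)$. So $\int g_{i+1}(t;\bar p,\bar p')\,dt$ is bounded by a constant times a positive power of $\eta$. The induction hypothesis, applied to $\bar p$, proves \eqref{eq:obs}.

\emph{Step 4: doubling the slack quickly.} We claim that there is an exponent $K$ with the following property. For every sufficiently short $[a,b]\subseteq I_0$ and for $R=(b-a)^{-K}$, there is a solution $w=(x,u)$ of $x'=Bu$ on $[a,b]$ with
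\begin{equation}\label{eq:double}
x(a)=0,\qquad w(t)\in-e(t)+R\,\Gamma_t\ \text{ a.e.},\qquad x(b)\in2x_e(b)+R\,X_b .
\end{equation}
Suppose that there is none for some $R\ge5$. The pairs $(w,x(b))$ with $x'=Bu$ and $x(a)=0$ form a closed subspace of $L^2\times\R^n$. Its orthogonal complement consists of the pairs $(\nu,-p(b))$ with $p\in H^1$ and $\nu=(p',B^Tp)$. The last two conditions in \eqref{eq:double} define a weakly compact convex subset of $L^2\times\R^n$. Strict separation gives a function $p$ such that
$$R\delta-\int_a^b\ip{\nu}{e}\,dt<2\ip{p(b)}{x_e(b)},\qquad\text{where}\quad\delta=\int_a^b\sigma_{\Gamma_t}(\nu)\,dt+\sigma_{X_b}(-p(b))\ge0 .$$
By \eqref{eq:ball}, $\ip{\nu}{e}+\rho|\nu|\le\sigma_{\Gamma_t}(\nu)$. Hence the left-hand side is at least $(R-1)\delta+\rho\int_a^b|\nu|$. We can therefore scale $p$ so that $\ip{p(b)}{x_e(b)}=1$. Then
$$\delta\le\frac2{R-1}\le\frac12,\qquad\rho\int_a^b|p'|\le2,\qquad\rho|p(b)|\le1+\delta,$$
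where the last inequality uses the ball in $X_b$. So \eqref{eq:obs} applies with $L=4/\rho$.

For every $w\in\mathcal E$ and $t\in[a,b]$,
$$\ip{p(t)}{x(t)}=\ip{p(b)}{x(b)}-\int_t^b\ip{\nu}{w}\,dr\ \ge\ \ip{p(b)}{x(b)}-\int_a^b\sigma_{\Gamma_r}(\nu)\,dr .$$
This gives $\sigma_{X_t}(-p(t))\le\delta$, so that $\int_a^b g_0(t;p,p')\,dt\le2\delta$. With $w=e$, it also gives $\ip{p(t)}{x_e(t)}\ge\frac12$. By \eqref{eq:obs}, we get $b-a\le C\int_a^b|p|\le CR^{-\gamma}$. The claim follows with $K=2/\gamma$.

\emph{Step 5: starting from zero slack.} For $j\ge j_0$, let $w_j$ solve \eqref{eq:double} on $I_j=[s+\frac1{j+1},s+\frac1j]$, with $R_j=(j(j+1))^K$. Extend it by zero to the left. By the last condition in \eqref{eq:double}, it can be extended to the right as an element of $2e+R_j\mathcal E$.

Let $w=\sum_{j\ge j_0}2^{-j}w_j$ and $\varepsilon=\sum_{j\ge j_0}2^{-j}R_j$. Then $x'=Bu$ and $x(s)=0$. We have $w(t)\in2^{-j}e(t)+\varepsilon\Gamma_t$ on $I_j$, and $w(t)\in2^{2-j_0}e(t)+\varepsilon\Gamma_t$ to the right of $I_{j_0}$. For large $j_0$, the two coefficients sum to at most one in both cases. Since $\Gamma_t$ is convex and contains $0$, \eqref{eq:ball} shows that $w$ is the required trajectory.
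\end{proof}

\begin{lemma}\label{lem:mult}
There are a scalar $\kappa\ge0$ and a function $p:(s_1,s_2)\to\R^n$ of locally bounded variation, with $(\kappa,p(t))\ne0$ for every $t$, such that for every trajectory $(x,u)$ on a subinterval, the function
\begin{equation}\label{eq:mult}
t\mapsto\ip{p(t)}{x^*(t)-x(t)}-\kappa\int^t\ip{\nabla q(r,x^*)}{x^*-x}\,dr
\end{equation}
is nondecreasing.
\end{lemma}

\begin{proof}
Let $w_j=(x_j,u_j)$ minimize $\int_{s_1}^{s_2}\big(q(t,x)+\frac j2\operatorname{dist}(w,\Gamma_t)^2\big)\,dt$ over the solutions of $x'=Bu$ with $u\in L^2$ and $x(s_i)=x^*(s_i)$. The $w_j$ are bounded in $L^2$, and every weak limit point is a trajectory that costs no more than $w^*$. By minimality and strict convexity, $x_j\to x^*$ uniformly.

Let $\nu_j=j\,(w_j-\operatorname{proj}_{\Gamma_t}w_j)$. The Euler--Lagrange equation says that $\nu_j=(p_j'-\nabla q(t,x_j),B^Tp_j)$ for some $p_j\in H^1$. If $w$ is a trajectory and $\Gamma_t$ contains the ball of radius $r(t)\ge0$ around $w(t)$, then $\ip{\nu_j}{w_j-w}\ge r|\nu_j|$. Therefore
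\begin{equation}\label{eq:pen}
\frac{d}{dt}\ip{p_j}{x_j-x}-\ip{\nabla q(t,x_j)}{x_j-x}\ \ge\ r(t)|\nu_j| .
\end{equation}
Integrate this over $[s_1,t]$ with $w=w^1$ and over $[t,s_2]$ with $w=w^2$. The boundary terms at $s_1$ and $s_2$ vanish. So on each compact interval $I'\subseteq(s_1,s_2)$, the variation of $p_j$ is at most $C_{I'}(1+|p_j(t)|)$, for every $t\in I'$. In particular, the numbers $1+|p_j(t)|$, $t\in I'$, are comparable to each other uniformly in $j$.

Fix $t_0\in(s_1,s_2)$. By Helly's theorem, a subsequence of $(1,p_j)/(1+|p_j(t_0)|)$ converges pointwise to a pair $(\kappa,p)$ of locally bounded variation, and this pair vanishes nowhere. Dividing \eqref{eq:pen} by $1+|p_j(t_0)|$, integrating, and passing to the limit shows that \eqref{eq:mult} is nondecreasing.
\end{proof}

Replace $J$ by $(s_1,s_2)$ and write $z=(x^*,p)$. Let $F$ be the definable set of tuples $(t,(x,\bar p),(B(t)u,\pi))$ such that
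\begin{equation}\label{eq:kkt}
(x,u)\in\Gamma_t\quad\text{and}\quad\big\langle\big(\pi-\kappa\nabla q(t,x),\,B(t)^T\bar p\big),\ w-(x,u)\big\rangle\le0\quad\forall w\in\Gamma_t .
\end{equation}
An \emph{extremal} is an analytic curve $\zeta$ with $(t,\zeta,\zeta')\in F$. Let $Q$ be the quadratic form $Q(x,\bar p)=\ip{\bar p}{x}$.

\begin{lemma}\label{lem:monotone}
If $\zeta$ and $\tilde\zeta$ are extremals, then $Q(z-\zeta)$ and $Q(\tilde\zeta-\zeta)$ are nondecreasing in time. If $z(s)=\zeta(s)$ and $\Sigma\cap(s,t)$ is non-negligible, then $Q(z(t)-\zeta(t))>0$.
\end{lemma}

\begin{proof}
Write $\zeta=(x,\bar p)$. Up to a constant, $Q(z-\zeta)$ is the sum of \eqref{eq:mult} and the two functions
$$\ip{\bar p}{x-x^*}-\kappa\int^t\ip{\nabla q(r,x)}{x-x^*}\,dr,\qquad\kappa\int^t\ip{\nabla q(r,x^*)-\nabla q(r,x)}{x^*-x}\,dr .$$
The first of these is nondecreasing by \eqref{eq:kkt}, and the second by convexity. The same computation applies to two extremals.

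If $z(s)=\zeta(s)$ and $Q(z(t)-\zeta(t))=0$, all three functions are constant on $[s,t]$. For $\kappa>0$ this gives $x^*=x$, so $\Sigma\cap(s,t)$ is empty. For $\kappa=0$ it gives $\ip{\bar p}{x^*}=\ip{\bar p}{x}$ with $\bar p(s)=p(s)\neq0$, which contradicts Lemma~\ref{lem:norel}.
\end{proof}

\subsection{The breakpoints have measure zero}

If $\Sigma$ had positive measure, $z$ would move between nearby extremals again and again, and each move would increase $Q$. By definability, formal moves of this kind would then be available at every point of an open set. We could arrange two sequences of them with the same endpoints, which monotonicity forbids.

\begin{proof}[Proof of Proposition~\ref{prop:main}(a)]
At almost every $t$, the function $z$ is differentiable, $(x^*)'=Bu^*$, and $w^*(t)\in\Gamma_t$. At such a time, differentiate \eqref{eq:mult} along the trajectory with constant control through an arbitrary interior point of $\Gamma_t$. This gives $(t,z(t),z'(t))\in F$.

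Lemma~\ref{lem:slide} now yields extremals $\zeta(\cdot,\lambda)$, $\lambda\in\Lambda\subseteq\R^d$, and a set $T'\subseteq\Sigma$. The function
$$Q_t(\lambda,\mu)=Q\big(\zeta(t,\lambda)-\zeta(t,\mu)\big)$$
is symmetric in $\lambda$ and $\mu$, zero for $\lambda=\mu$, and nondecreasing in $t$. Call $(t,\lambda')$ a \emph{successor} of $(s,\lambda)$ if
$$t>s,\qquad Q_t(\lambda',\lambda)>0,\qquad Q_t(\lambda',\mu)\ge Q_s(\lambda,\mu)\quad\forall\mu\in\Lambda .$$
The set $Y$ of points that have arbitrarily close successors is definable. By Lemma~\ref{lem:monotone}, it contains $(s,\lambda(s))$ for every thick point $s$ of $T'$. By Lemma~\ref{lem:slide}(iii), it has an interior point.

Choose definably a successor $\Phi(s,\lambda,\varepsilon)$ within distance $\varepsilon$ of each $(s,\lambda)\in Y$. By (D3), with $\varepsilon$ as the last coordinate, $\Phi$ is continuous on $U\times(0,\varepsilon_0)$ for some open box $U\subseteq Y$ and some $\varepsilon_0>0$. It extends continuously by $\Phi(s,\lambda,0)=(s,\lambda)$.

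Fix $\lambda_0$ and $\tau_0<\dots<\tau_{d+1}$ with $(\tau_i,\lambda_0)\in U$. For small $\theta=(\theta_0,\dots,\theta_d)\ge0$, define recursively
$$(t_i,\lambda_{i+1})=\Phi(\tau_i,\lambda_i,\theta_i),\qquad i=0,\dots,d .$$
Then $t_i<\tau_{i+1}$, and each $\lambda_i=\lambda_i(\theta)$ is continuous. Write $\theta^+$ and $\theta^-$ for the positive and negative parts of a vector $\theta$. The map $\theta\mapsto\lambda_{d+1}(\theta^+)-\lambda_{d+1}(\theta^-)$ from a small sphere in $\R^{d+1}$ to $\R^d$ is continuous and odd. By the Borsuk--Ulam theorem, it has a zero $\theta$.

Consider the numbers $Q_{\tau_i}(\lambda_i(\theta^+),\lambda_i(\theta^-))$ for $i=0,\dots,d+1$. At each step at most one of the two sequences moves, so these numbers are nondecreasing. They are positive after the first step with $\theta_i\ne0$, since the two sequences agree before that step. But the last number is zero. This contradiction completes the proof.
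\end{proof}

\section{The Linear Case: Countably Many Breakpoints}\label{sec:lp}

\begin{thm}\label{thm:lp}
If \eqref{eq:tvsdp} is a CLP, the solution in Theorem~\ref{thm:sdp} can be chosen to have at most countably many breakpoints.
\end{thm}

The example in the introduction shows that ``countably'' cannot be replaced by ``finitely''. For a CLP, the system in the proof of Theorem~\ref{thm:sdp} is polyhedral, so it remains to prove Proposition~\ref{prop:main}(b). Lemmas~\ref{lem:norel}--\ref{lem:monotone} are available with ``negligible'' meaning countable. The new difficulty is that $p$ need not be differentiable at any point of $\Sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:main}(b)]
We may assume that no row of $M$ vanishes anywhere on $J$. Let $T$ be the uncountable set of points of $\Sigma$ at which $p$ is continuous. Consider families of affine subspaces $S_t=\{\bar z\mid L(t)\bar z=l(t)\}$ over subintervals of $J$, with $L,l$ analytic and $L$ of full row rank. Take one of least dimension for which $T_S=\{t\in T\mid z(t)\in S_t\}$ is uncountable. By this choice,
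\begin{itemize}
\item[($*$)] an affine function of $\bar z$ with analytic coefficients either vanishes on every $S_t$, or vanishes at $z(t)$ for only countably many $t\in T_S$.
\end{itemize}

We first show that at each thick point $t$ of $T_S$, there is a pair $(u,\pi)$ that satisfies \eqref{eq:kkt} at $z(t)$ together with the tangency condition
\begin{equation}\label{eq:tan}
L(t)\,(B(t)u,\pi)+L'(t)z(t)=l'(t).
\end{equation}
Let $h\downarrow0$ with $t+h\in T_S$. Let $u_h$ be the average of $u^*$ on $[t,t+h]$, and let $\pi_h=(p(t+h)-p(t))/h$. Then $(u_h,\pi_h)$ satisfies \eqref{eq:tan} and $M(t)(x^*(t),u_h)\le b(t)$ up to errors $o(1)$.

Let $w=(x_0,u_0)$ be a vertex of $\Gamma_t$. For a large constant $C$, the trajectory with constant control starting at $(1-Ch)w+Ch\,e(t)$ is feasible on $[t,t+h]$. Applying \eqref{eq:mult} to it and dividing by $h$ gives
$$\ip{\pi_h-\kappa\nabla q(t,x^*)}{x_0-x^*(t)}+\ip{B^Tp(t)}{u_0-u_h}\le O\big(h+|p(t+h)-p(t)|\big)=o(1).$$
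Thus \eqref{eq:kkt} and \eqref{eq:tan} form a finite system of linear inequalities in $(u,\pi)$ that is solvable with arbitrarily small error. By Farkas's lemma, it is solvable exactly.

Next, \eqref{eq:kkt} holds if and only if, for some set $\mathcal I$ of rows and some $\mu\ge0$ supported on $\mathcal I$,
$$M(x,u)\le b,\qquad M_{\mathcal I}(x,u)=b_{\mathcal I},\qquad\big(\pi-\kappa\nabla q(t,x),B^T\bar p\big)=M^T\mu .$$
For fixed $\mathcal I$, these conditions and \eqref{eq:tan} form a linear system in $(u,\pi,\mu)$. Its matrix depends only on $t$, and its right-hand side is affine in $(x,\bar p)$. A solvable system of linear inequalities has a solution obtained from a nonsingular square subsystem by setting the remaining unknowns to zero. There are finitely many such formulas. So one of them, with analytic coefficients on some subinterval, gives a solution at $z(t)$ for uncountably many $t\in T_S$.

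By ($*$), the slack of each inequality under this formula either vanishes on every $S_t$, or is positive at $z(t)$ for all but countably many of these $t$. Near a suitable thick point, the formula therefore defines an affine vector field, tangent to the family $S_t$, whose integral curves are extremals. We obtain extremals $\zeta(\cdot,\lambda)$ that are \emph{affine} in $\lambda\in\Lambda$, an uncountable set $T'\subseteq\Sigma$, and a continuous map $\lambda:T'\to\operatorname{int}\Lambda$ with $z(t)=\zeta(t,\lambda(t))$.

Now $Q(\zeta(t,\lambda)-\zeta(t,\lambda'))=\ip{H_t(\lambda-\lambda')}{\lambda-\lambda'}$ for an analytic family of symmetric matrices $H_t$. Take a thick point $s$ of $T'$ near which $H_t$ has constant rank. There is then a constant $K>0$ with $\ip{H_t\delta}{\delta}\le K|H_t\delta|^2$ for all $\delta$ and all $t$ near $s$. Let $t>s$ be a point of $T'$ close to $s$, and put $\delta=\lambda(t)-\lambda(s)$ and $\eta=KH_t\delta$. Lemma~\ref{lem:monotone}, applied to the extremal with parameter $\lambda(s)+\eta$, gives
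$$0\le\ip{H_t(\delta-\eta)}{\delta-\eta}-\ip{H_s\eta}{\eta}\le\big(K^2\|H_t-H_s\|-K\big)\,|H_t\delta|^2 .$$
Hence $H_t\delta=0$. But the same lemma, applied to the extremal with parameter $\lambda(s)$, gives $\ip{H_t\delta}{\delta}>0$, a contradiction.
\end{proof}

\section{The Nonconvex Case: Breakpoints of Positive Measure}\label{sec:cantor}

For a scalar function $u$ and a constant $M$, let $y(t)=M\int_0^t\frac{(t-s)^{19}}{19!}u(s)\,ds$, so that $y^{(20)}=Mu$. The functions $y,y',\dots,y^{(19)}$ are kernel terms. The following problem is therefore a CLP with one added polynomial equation:
\begin{equation}\label{eq:poly}
\begin{array}{ll}
\underset{u}{\max}&\int_0^1y(t)\,dt\\[1mm]
\text{subject to}&|u(t)|\le1,\quad y(t)\le M(1-t),\quad R\big(t,y,y',\dots,y^{(19)}\big)=0\qquad\forall t\in[0,1]\text{ a.e.}
\end{array}
\end{equation}

\begin{thm}\label{thm:cantor}
There are a positive integer $M$ and a nonnegative polynomial $R$ with integer coefficients for which \eqref{eq:poly} has an optimal solution, and the breakpoints of every optimal solution $u$ form a Cantor set of measure greater than $\frac9{10}$. No function equal to $u$ almost everywhere is continuous at any point of this set.
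\end{thm}

\begin{cor}\label{cor:agrachev}
There are polynomial vector fields $f,g$ on $\R^{23}$, and two points joined by a time-optimal trajectory of \eqref{eq:affine}, such that every trajectory joining them has a set of switching points of positive measure.
\end{cor}

The equation $R=0$ will force $y$ to be a sum of bumps with disjoint supports. Each bump contains two oscillators and can end only when both have completed a whole number of turns. This restricts its support to a dense family of intervals of small total length, and optimality forces these intervals to be packed densely.

\begin{definition}
A \emph{wave} is a function
\begin{equation}\label{eq:wave}
W(t)=\gamma\big((t-m)^2-\eta\big)^2+\frac{1-\cos(\alpha t+\phi)}{\alpha^2}+\frac{1-\cos(\beta t+\psi)}{\beta^2}
\end{equation}
whose real parameters satisfy
$$\alpha>0,\qquad\beta=(m+2)\alpha,\qquad\alpha^6\eta^4=1,\qquad(24\gamma)^5(\alpha\beta)^{18}(\alpha^2-\beta^2)^4=1 .$$
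\end{definition}

These conditions imply that $\gamma>0$, $\beta\ne0$, and $\beta^2\ne\alpha^2$. Let $Z\subseteq\R^{20}$ be the set of all points $(t,W(t),W'(t),\dots,W^{(18)}(t))$ with $t\in\R$ and $W$ a wave. For a sequence $W_0,W_1,\dots$, let $\Delta=\det(W_{i+j})_{0\le i,j\le8}$.

\begin{lemma}\label{lem:Z}
The set $Z$ is the real zero set of finitely many rational polynomials, and $\Delta=1$ on $Z$. If $W$ is a $C^{18}$ function on an interval and $(t,W(t),\dots,W^{(18)}(t))\in Z$ for all $t$, then $W$ is the restriction of a wave.
\end{lemma}

\begin{proof}
Write $D=d/dt$. A wave satisfies $\chi(D)W=0$ for $\chi=X^5(X^2+\alpha^2)(X^2+\beta^2)$. At any time $t$, $\Delta$ is the Gram determinant of the form $(P_1,P_2)\mapsto(P_1P_2)(D)W(t)$ on $\R[X]/(\chi)$ in the monomial basis. The Chinese remainder theorem splits this form into three blocks, with determinants $(24\gamma)^5$, $-\alpha^{-2}$, and $-\beta^{-2}$. The change of basis has determinant $\pm(\alpha\beta)^{10}(\alpha^2-\beta^2)^2$, the product of the pairwise resultants. Hence
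$$\Delta=(24\gamma)^5(\alpha\beta)^{18}(\alpha^2-\beta^2)^4=1 .$$

We now impose equations on a point $(t,W_0,\dots,W_{18})$ in three stages. All of them hold on $Z$. Every denominator is nonzero once the earlier equations hold, so denominators can be cleared.

First, require $\Delta=1$. There is then a unique monic $\chi=\sum_{j\le9}\chi_jX^j$, with coefficients polynomial in the $W_i$, such that
\begin{equation}\label{eq:rec}
\textstyle\sum_{j=0}^9\chi_jW_{i+j}=0
\end{equation}
for $i=0,\dots,8$. Require \eqref{eq:rec} also for $i=9$, and require that $\chi$ have the form $X^5(X^4+e_1X^2+e_2)$. The $W_i$ are then the derivatives at $t$ of a unique solution $W$ of $\chi(D)W=0$. Since $\Delta\ne0$, this solution satisfies no homogeneous linear equation of lower order with constant coefficients.

Second, $P=(D^4+e_1D^2+e_2)W$ is consequently a polynomial of degree exactly four. Put
$$m=t-\frac{P'''(t)}{P''''},\qquad A=\frac{e_1}{1+(m+2)^2},\qquad B=(m+2)^2A .$$
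Require $e_2=AB$ and $(P'''')^5(AB)^4(A-B)^4=1$. Then $\chi=X^5(X^2+A)(X^2+B)$ has pairwise coprime factors. So there is a unique decomposition
$$W(\tau)=\sum_{i=0}^4c_i(\tau-m)^i+W_A(\tau)+W_B(\tau),\qquad W_A''=-AW_A,\quad W_B''=-BW_B .$$
The $c_i$ and the derivatives of $W_A$ and $W_B$ at $t$ are rational functions of the point. We have $c_3=0$ and $P''''=24c_4AB$.

Third, put $\eta=-c_2/(2c_4)$ and require
\begin{gather*}
c_1=0,\qquad c_0=c_4\eta^2+\tfrac1A+\tfrac1B,\qquad A^3\eta^4=1,\\
A^2W_A(t)^2+AW_A'(t)^2=B^2W_B(t)^2+BW_B'(t)^2=1 .
\end{gather*}
Then $A$ and $B$ are positive, and $W$ is a wave with $\alpha=\sqrt A$ and $\gamma=c_4$. So these equations define $Z$.

For the last claim, the coefficients $\chi_j(t)$ along the given function are $C^1$. Differentiate the $i$-th equation \eqref{eq:rec} and subtract the $(i+1)$-th. This gives $\sum_{j\le8}\chi_j'W^{(i+j)}=0$ for $i=0,\dots,8$. Since $\Delta=1$, the polynomial $\chi$ is constant. Hence $W$ coincides with the wave that has the same derivatives at any one time.
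\end{proof}

A wave vanishes only to second order, so it cannot be glued smoothly to zero. We use its tenth power instead.

\begin{lemma}\label{lem:R}
There is a nonnegative polynomial $R$ with integer coefficients such that a $C^{19}$ function $y$ satisfies $R(t,y,\dots,y^{(19)})\equiv0$ if and only if, on each component of $\{y\ne0\}$, it is the tenth power of a wave.
\end{lemma}

\begin{proof}
Where $y\ne0$, we have $(|y|^{1/10})^{(j)}=|y|^{1/10}r_j$, where $r_j$ is a rational polynomial in $y'/y,\dots,y^{(j)}/y$. Let $W=y\,\Delta(r_0,\dots,r_{16})$ and consider the conditions
$$W^{10}=y,\qquad(t,Wr_0,\dots,Wr_{18})\in Z .$$
By Lemma~\ref{lem:Z}, these are finitely many equations whose denominators are powers of $y$. Multiply each by an integer and by a power of $y$, so that it becomes an integer polynomial that vanishes when $y=0$. Let $R$ be the sum of the squares of these polynomials.

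If $y=\tilde W^{10}\neq0$ for a wave $\tilde W$, then $\Delta(r)=\tilde W^{-9}$. So $W=\tilde W$ and $R=0$. Conversely, suppose that $R=0$ and $y\ne0$ on an interval. Then $W$ is continuous and $W^{10}=y$, so $W=\pm y^{1/10}$ with a fixed sign. Hence $W^{(j)}=Wr_j$, and $W$ is a wave by Lemma~\ref{lem:Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cantor}]
Take $R$ from Lemma~\ref{lem:R}. Every $C^{19}$ solution of $R=0$ is nonnegative, so a feasible $y$ vanishes at $0$ and $1$.

Let $y$ be any $C^{19}$ solution of $R=0$ on $[0,1]$ with $y(0)=y(1)=0$. On a component of $\{y\ne0\}$, we have $y=W^{10}$ for a wave that vanishes at both ends. The three terms of \eqref{eq:wave} are nonnegative, so each of them vanishes there. The ends are therefore $m\pm h$ with $h=\sqrt\eta$, and $\alpha h$ and $\beta h$ are integer multiples of $\pi$. Write $\alpha h=\pi q$. Then $\beta=(m+2)\alpha$ shows that $mq$ is an integer, and $\alpha^3h^4=1$ gives $h=(\pi q)^{-3}$. So the component is one of the intervals
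$$I_{p,q}=\Big(\frac pq-\frac1{(\pi q)^3},\ \frac pq+\frac1{(\pi q)^3}\Big),\qquad p,q\in\mathbb Z,\quad0<p<q .$$
The total length of all these intervals is at most $2\pi^{-3}\sum_{q\ge2}q^{-2}<\frac1{10}$.

For each $I=I_{p,q}$, exactly one wave $W$ vanishes at both ends, and it is positive in between. Let $y_I$ equal $W^{10}$ on $I$ and zero elsewhere. Here $\alpha=(\pi q)^4$, $2\alpha<\beta<3\alpha$, and $\gamma\le\alpha^{-2}$. Hence $|W^{(j)}|\le C\alpha^{j-2}$ on $I$ for $0\le j\le20$. By the Leibniz rule, $|y_I^{(20)}|\le M$ on $I$ for an integer $M$ that does not depend on $I$. This is our choice of $M$. At the ends of $I$ we have $W=W'=0$ and $W''\ge2$. So $y_I$ is $C^{19}$, and the limits of $y_I^{(20)}$ at the ends, from inside $I$, are at least $20!$.

Call a family $\mathcal P$ of pairwise disjoint intervals $I_{p,q}$ a \emph{packing}. We have shown that every $y$ as above equals $\sum_{I\in\mathcal P}y_I$ for some packing. Conversely, for any packing, $u=\frac1M\sum_{I\in\mathcal P}y_I^{(20)}$ is bounded by one and produces this sum, by dominated convergence. The sum vanishes at $t=1$ with its first $19$ derivatives and has $|y'|\le M$, so it is feasible.

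The packings form a compact subset of $\{0,1\}^{\mathbb N}$, and the positive numbers $\int y_I$ are summable. Hence an optimal packing exists. The union of any optimal packing $\mathcal P$ is dense in $[0,1]$, because an open interval that it misses would contain some $I_{p,q}$, which could be added. Its complement $\mathcal K$ is therefore compact, nowhere dense, and of measure greater than $\frac9{10}$. The control is analytic outside $\mathcal K$.

Since $\pi^3$ is irrational, no two disjoint intervals $I_{p,q}$ share an endpoint, and none ends at $0$ or $1$. So every neighborhood of a point of $\mathcal K$ meets infinitely many intervals of $\mathcal P$. As their lengths tend to zero, every such neighborhood contains one of them. On that interval, $u$ has mean zero and has limits of at least $20!/M$ at the ends. Thus $\mathcal K$ is perfect, and the essential oscillation of $u$ at each of its points is at least $20!/M$.
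\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:agrachev}]
Consider the system
$$\tau'=1,\quad y_i'=y_{i+1}\ \ (0\le i\le18),\quad y_{19}'=Mu,\quad v_1'=R(\tau,y_0,\dots,y_{19}),\quad v_2'=y_0 .$$
The first point is the origin. The second has $\tau=1$, $v_2$ equal to the optimal value of \eqref{eq:poly}, and all other coordinates zero. An optimal packing gives a trajectory joining them. Every trajectory joining them takes time one and is therefore time-optimal. Since $R\ge0$ and $v_1(1)=0$, it satisfies $R=0$ throughout, so it comes from a packing. The value of $v_2(1)$ forces this packing to be optimal, and Theorem~\ref{thm:cantor} applies.
\end{proof}

\section{Future Research Directions}\label{sec:future}

We have not been able to decide whether countably many breakpoints suffice for every TV-SDP. Lemmas~\ref{lem:norel}--\ref{lem:monotone} do not use polyhedrality. What is missing is a family of extremals through an uncountable null set of breakpoints. In Section~\ref{sec:lp} this came from Farkas's lemma, whose semidefinite analogue fails for weakly infeasible systems.

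Our results are also qualitative. For a CLP, can the number of levels at which breakpoints accumulate be bounded in terms of the size and degree of the data? Bounds on the rate of accumulation would help to explain how well adaptive piecewise-polynomial methods can perform.

Finally, we made no attempt to minimize the dimension in Corollary~\ref{cor:agrachev}. Fuller's problem gives infinitely many switching points in dimension three. We would like to know the least dimension in which an analytic system can force uncountably many.

\end{document}
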